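\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\numberwithin{equation}{section}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\corank}{corank}
\newcommand\A{\mathscr A}
\newcommand\FS{\mathcal{FS}}
\newcommand\FF{\mathcal{FF}}
\newcommand\G{\mathcal G}
\newcommand\W{\mathcal W}
\newcommand\cL{\mathcal L}
\newcommand\Z{\mathbf Z}
\newcommand\IA{\mathrm{IA}_n(\Z/3)}
\newcommand\eps{\varepsilon}

\title{Free factor complexes:\\ Stable translation lengths and acylindricity}
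\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Out(F_n)$ acts acylindrically on the free factor complex. We also prove a conjecture of Handel and Mosher: the stable translation lengths of fully irreducible elements of $\Out(\Gamma;\A)$ on the complex of relative free factor systems have a uniform positive lower bound. Both proofs use a function on free splittings, their \emph{scale}, which records how long a leaf segment must be in order to force the crossing of an edge.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a group with a free factor system $\A$. The group $\Out(\Gamma;\A)$ acts on two hyperbolic complexes, the free splitting complex $\FS(\Gamma;\A)$ and the complex of free factor systems $\FF(\Gamma;\A)$, and a Lipschitz projection maps the first to the second \cite{HM1}. Handel and Mosher proved that the positive stable translation lengths on $\FS(\Gamma;\A)$ are bounded away from zero \cite[Theorem A]{HM3}. They conjectured the same for $\FF(\Gamma;\A)$ \cite[Section 5.3]{HM3}, where the loxodromic elements are the fully irreducible ones \cite[Theorem 4.1]{GH}. We prove this conjecture, and for free groups we prove a stronger statement.

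\begin{TheoremA}
There exists $A=A(\Gamma;\A)>0$ such that every $\phi\in\Out(\Gamma;\A)$ which is fully irreducible rel $\A$ has stable translation length $\tau^{\FF}_\phi\ge A$ on $\FF(\Gamma;\A)$.
\end{TheoremA}

\begin{TheoremB}
For $n\ge3$ the action of $\Out(F_n)$ on the free factor complex is acylindrical. That is, for each $D$ there exist $R$ and $M$ such that, whenever $d(x,y)\ge R$, at most $M$ elements move both $x$ and $y$ by at most $D$.
\end{TheoremB}

The constant $A$ depends only on $|\A|$ and $\corank(\A)$. We assume throughout that $(\Gamma;\A)$ is non-exceptional, meaning that $\FF(\Gamma;\A)$ has positive dimension; the remaining cases are discussed in \cite[Section 5]{HM3}. The free factor complex is equivariantly quasi-isometric to $\FF(F_n;\emptyset)$ \cite[Proposition 6.3]{HM1}, so we work with the latter. Combined with the upper bound of \cite[Section 5.1]{HM3}, Theorem A gives $A\le\tau^{\FF}_\phi\le B\log\lambda_\phi$.

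Theorem B is the analogue of Bowditch's theorem for curve complexes \cite{Bow}. Bestvina and Feighn proved that each fully irreducible element of $\Out(F_n)$ satisfies the WPD condition \cite{BF}, with constants depending on the element. The case $D=0$ is due to Bestvina, Mann and Reynolds; see \cite{CFKM}. The statement of Theorem A was left open in \cite{HM3} even for $\Out(F_n)$, and it remains a conjecture in the recent overview \cite{HM4}.

\subsection*{Methods of proof, based on the scale of a free splitting}

\paragraph{The scale (Section \ref{SecScale}).} Fix a fully irreducible $\phi$ with expansion factor $\lambda$. The scale $\rho(S)$ of a free splitting $S$ is the least length of a tile of $\phi$ which forces every line through it to cross a given edge of $S$. It satisfies $\rho(\phi S)=\lambda\rho(S)$, and $\log_\lambda\rho$ is Lipschitz on $\FS(\Gamma;\A)$ with a uniform constant. This is in the spirit of the nesting lemma of Masur and Minsky \cite{MM}. The proof uses a short form of the argument by which uniform filling exponents are found in \cite[Section 4.3]{HM3}.

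\paragraph{The lower bound (Section \ref{SecLower}).} The main step is to show that $\log_\lambda\rho$ is also uniformly coarsely Lipschitz on $\FF(\Gamma;\A)$. If it is not, a greedy fold sequence contains a tree with a very short loop, surrounded by a closed chain of nearly asymptotic leaf segments. There are only boundedly many such asymptotic directions, so each is nearly periodic, and this forces the chain to close up exactly. Greedy folding and the unfolding of illegal turns come from \cite{BF}. The count of asymptotic directions resembles the bounds on asymptotic pairs in subshifts found in \cite{DDMP,EM}.

\paragraph{Acylindricity (Section \ref{SecAcyl}).} We first show that, in a torsion-free subgroup of finite index, a nontrivial element which almost fixes a long geodesic is fully irreducible. For this we restrict splittings to a free factor, as in \cite{BF2}, and exploit local finiteness, as Webb does for curves \cite{Webb}. We then fix one such element $\phi$ and show that all the others carry a suitable loop to a loop made of tiles of $\phi$. Lengths of such loops are linear functions of boundedly many weights. A pigeonhole argument on the logarithms of the weights finishes the proof.

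\paragraph{Remarks and questions.} The orbit diameter conjecture of \cite[Section 5.2]{HM3} follows from hyperbolicity alone. An element which is not fully irreducible has a finite orbit in $\FF(\Gamma;\A)$. The quasi-centers of that orbit form an invariant set whose diameter is bounded in terms of the hyperbolicity constant \cite[Lemma III.$\Gamma$.3.3]{BH}, and that constant is uniform \cite{HM1}.

We do not estimate $A$, and we make no claim about acylindricity when $\A\neq\emptyset$. The questions in \cite{HM3} about invariant geodesic axes are not answered here.

\section{Tiles and the scale of a free splitting}\label{SecScale}

\subsection{Terminology review}

We follow the terminology of \cite[Section 2.1]{HM3}, except that $\Out(\Gamma;\A)$ acts on the left. Free splittings and free factors are always relative to $\A$. Put $N=|\A|+\corank(\A)$. A Grushko splitting has at most $3N$ orbits of natural edges. The projection $\pr\colon\FS\to\FF$ is Lipschitz and coarsely equivariant, and $\pr S$ is elliptic in $S$ or in a collapse of $S$.

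An element or subgroup is \emph{peripheral} if it fixes a point in a Grushko splitting; this includes the trivial group. Every nonperipheral subgroup lies in a smallest free factor. Free factors have Kurosh rank at most $N$, and nested free factors of equal Kurosh rank are equal \cite[Lemma 2.9]{HM2}. A subgroup \emph{fills} if it lies in no proper free factor, or equivalently if it fixes no point of any free splitting. A tuple $(g_0,\dots,g_N)$ \emph{fills} if the elements $g_jg_0^{-1}$ generate a filling subgroup.

\begin{description}
\item[Hull Property.] If $(g_0,\dots,g_N)$ fills and $\sigma$ is an edge of a free splitting, then the convex hull of the edges $g_j\sigma$ contains an edge of every orbit.
\end{description}
Indeed, if an orbit were missed, we could collapse all other edges. The hull would map to one vertex, fixed by every $g_jg_0^{-1}$.

The end spaces of all Grushko splittings are canonically identified, and a \emph{line} is a pair of distinct ends. An edge of any free splitting $S$ partitions the ends into two sides, and this partition is unchanged if other edges are collapsed. A line \emph{crosses} the edge if its ends lie on opposite sides. The edges crossed by a line $\ell$ form a path $\ell_S$, possibly empty. It is empty if $\ell$ is the axis of an element that is elliptic in $S$.

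For a metric Grushko splitting $Y$, let $\vol Y$ be the total length of $Y/\Gamma$. A \emph{morphism} is an equivariant map which is isometric on each edge of some subdivision. We use bounded cancellation in the following form (\cite[Lemma 3.1]{BFH}, \cite[Lemma 4.14]{HM2}): a morphism $q$ defined on $Y$ maps each path $[x,y]$ into the $(\vol Y)$-neighborhood of $[qx,qy]$.

\subsection{Tiles}

Fix $\phi$ fully irreducible rel $\A$. It is loxodromic on $\FF$ by \cite{GH}, hence on $\FS$. By \cite[Sections 4.1 and 4.2]{HM3}, which build on \cite{FM}, it has a train track representative $f\colon T\to T$, twisted by some $\Phi\in\Aut(\Gamma;\A)$, with two properties. The tree $T$ is a Grushko splitting with its natural edges. Also, for some $\kappa=\kappa(N)$, each path $f^\kappa(e)$ crosses at least four translates of every edge.

Let $\lambda$ be the expansion factor and give $T$ the eigenmetric of volume $1$. Then $\lambda^\kappa\ge4$, and every edge has length at least $\lambda^{-\kappa}$. We write
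$$x\lesssim y\quad\text{if}\quad x\le\lambda^Cy,\qquad\qquad x\asymp y\quad\text{if}\quad x\lesssim y\lesssim x,$$
where $C$ always denotes a constant depending only on $N$. Since $\lambda^\kappa\ge 4$, this notation absorbs multiplicative constants.

Let $T_t$ be $\phi^{-t}T$, rescaled to have volume $\lambda^{-t}$, for $t\in\Z$. The map $f$ gives morphisms $T_t\to T_{t+1}$. Let $T_\infty$ be the limit $\mathbf R$-tree, and write $\pi$ for the maps to $T_\infty$. The group $E=\Gamma\rtimes\langle\Phi\rangle$ acts on $T_\infty$. An element of \emph{degree} $p$, meaning an element of $\Gamma\Phi^p$, carries $T_t$ to $T_{t-p}$ and multiplies distances by $\lambda^p$. If $p\ne0$ it has a unique fixed point in the completion of $T_\infty$.

A \emph{tile of level $t$} is the $\pi$-image of an edge of $T_t$. It is a segment of length $\asymp\lambda^{-t}$, and $E$ permutes the tiles. A \emph{leaf segment} is a nondegenerate subsegment of a tile. By the choice of $\kappa$, every leaf segment of length at least $\lambda^C|J|$ contains a translate of the tile $J$.

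A line $\ell$ \emph{passes through} a segment $J\subset T_\infty$ if $J\subset\pi(\ell_{T_t})$ for all $t$. The sets $\pi(\ell_{T_t})$ decrease as $t$ increases. By the train track property, each edge of $T_t$ extends to a line embedded by $\pi$, so some line passes through each tile.

\begin{lemma}\label{LemRecog}
Let $Y\to T_w$ be a morphism, let $v=\vol Y$, and let $\gamma$ be a path in $Y$.
\begin{enumerate}
\item Suppose the endpoints of $\gamma$ map to the endpoints of a segment $J\subset T_\infty$, and $x\in\gamma$ maps to a point farther than $v$ from both. Then $x$ lies on every path or line of $Y$ whose image contains $J$. In particular it lies on every line through $J$.
\item If $\pi$ embeds $\gamma$, then every line containing $\gamma$ passes through $\pi(\gamma)$ with length $v$ removed from each end.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $\gamma=[y_1,y_2]$ and choose $z_j$ on the other path with $\pi z_j=\pi y_j$. By bounded cancellation, $[y_j,z_j]$ maps into the $v$-ball about $\pi y_j$, so it misses $x$. Hence $x\in[z_1,z_2]$. Item (2) is bounded cancellation for the maps $Y\to T_t$, $t\ge w$.
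\end{proof}

\begin{lemma}\label{LemChain}
If $G\le\Gamma$ is nonperipheral and $\theta\in E$ has nonzero degree, then the subgroups $\theta^jG\theta^{-j}$, $0\le j<N$, generate a filling subgroup.
\end{lemma}

\begin{proof}
Let $B_k$ be the smallest free factor containing those with $j\le k$. If $B_k=B_{k+1}$ then $\theta B_k\theta^{-1}\le B_k$. Equality holds by Kurosh rank, so $B_k=\Gamma$ by full irreducibility. Thus the Kurosh rank increases until it reaches $N$.
\end{proof}

\begin{lemma}\label{LemReturns}
For every tile $J$, every leaf segment of length at least $\lambda^C|J|$ contains translates $g_0J,\dots,g_NJ$ such that $(g_0,\dots,g_N)$ fills.
\end{lemma}

\begin{proof}
The path $f^\kappa(e)$ crosses two translates of $e$ with the same orientation. So there are $\theta\in E$ of degree $\kappa$ and a nonperipheral $c\in\Gamma$ with $\theta J\supset J\cup cJ$. Then $\theta^{j+1}J\supset(\theta^jc\theta^{-j})\theta^jJ\supset(\theta^jc\theta^{-j})J$. Thus $\theta^NJ$ contains $J$ and its translates by $\theta^jc\theta^{-j}$ for $0\le j<N$. Apply Lemma \ref{LemChain}, and note that each sufficiently long leaf segment contains a translate of the tile $\theta^NJ$.
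\end{proof}

\subsection{The scale}

\begin{definition}
A tile $J$ \emph{determines} an edge or a turn of a free splitting $S$ if every line through $J$ crosses it. The \emph{scale} $\rho(S)$ is the infimum of the lengths of tiles that determine an edge of $S$.
\end{definition}

\begin{proposition}\label{PropScale}
The scale is positive and finite, and $\rho(\phi S)=\lambda\rho(S)$. Furthermore:
\begin{enumerate}
\item if $S$ is a collapse of $S'$ then $\rho(S)\asymp\rho(S')$;
\item if there is a morphism $Y\to T_w$ then $\rho(Y)\lesssim\vol Y$;
\item $\rho(T_t)\asymp\lambda^{-t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The formula for $\rho(\phi S)$ is equivariance. In (1), clearly $\rho(S')\le\rho(S)$. Suppose $J$ determines an edge $\sigma$ of $S'$. By Lemma \ref{LemReturns}, a tile of length $\lesssim|J|$ determines a filling tuple of translates of $\sigma$, and hence their convex hull. By the Hull Property it determines an edge that survives in $S$.

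Item (2) follows from Lemma \ref{LemRecog}(1), applied to a tile of length $\asymp\vol Y$ that is longer than $3\vol Y$.

For (3), suppose $J$ determines an edge $\sigma$ of $T_t$. A long tile $K$ lies in the image of a line $\ell\subset T_t$ embedded by $\pi$, and it contains $\gtrsim|K|/|J|$ translates $gJ$. The line $\ell$ crosses the distinct edges $g\sigma$. Their images have length $\gtrsim\lambda^{-t}$ and lie within a distance of $K$ that does not depend on $K$. Letting $|K|\to\infty$ gives $|J|\gtrsim\lambda^{-t}$.

Positivity and finiteness follow from (1), (3) and connectivity of $\FS$.
\end{proof}

\section{The lower bound in Theorem A}\label{SecLower}

This section proves the following theorem, which we apply first.

\begin{theorem}[Scale Theorem]\label{ThmScale}
If a nonperipheral element $b$ is elliptic in a free splitting $S$, then its axis passes through a tile of length $\gtrsim\rho(S)$.
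\end{theorem}

\begin{corollary}\label{CorLip}
For all free splittings $S,S'$,
$$|\log_\lambda\rho(S)-\log_\lambda\rho(S')|\le C\bigl(d_{\FF}(\pr S,\pr S')+1\bigr).$$
\end{corollary}

\begin{proof}
Suppose a nonperipheral $b$ is elliptic in both $S$ and $S'$. The tile given by the theorem contains no tile that determines an edge of $S'$, so its length is $\lesssim\rho(S')$. By symmetry, $\rho(S)\asymp\rho(S')$. Now follow an edge path in $\FF$. Each vertex is elliptic in some splitting, and adjacent vertices carry a common nonperipheral element. At the two ends use Proposition \ref{PropScale}(1).
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $S'=\phi^kS$. The left side of the inequality equals $k$. Divide by $k$ and let $k\to\infty$ to obtain $\tau^{\FF}_\phi\ge1/C$.
\end{proof}

Sections \ref{SecGreedy} and \ref{SecStrands} set up the proof of the Scale Theorem. Section \ref{SecArms} establishes the periodicity of nearly asymptotic leaf segments, and Section \ref{SecChain} applies it to a closed chain.

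\subsection{Greedy fold sequences}\label{SecGreedy}

Let $S$ be a one-edge free splitting with a nonperipheral vertex group, and let $w\in\Z$. Form a Grushko splitting $Y_0$ by blowing up each vertex of $S$ to the minimal subtree of its stabilizer in $T_w$. Attach the edges of $S$ equivariantly at vertices of $T_w$ lying in these subtrees, so that the two ends of an edge correspond to distinct points of $T_w$. Let $q\colon Y_0\to T_w$ be the inclusion on each subtree and an embedding on each remaining edge. Every point of $Y_0$ is interior to an arc embedded by $q$.

Cut each edge of $T_w$ into two \emph{edgelets} of equal length, coloring the old vertices black and the midpoints white. Pull back the subdivision, coloring and metric to $Y_0$. A turn is \emph{illegal} if its two edgelets have the same image in $T_w$. A path is \emph{legal} if it has no illegal turn, that is, if it embeds in $T_w$.

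All illegal turns of $Y_0$ are at black vertices. Suppose all illegal turns of $Y_r$ are at vertices of one color. Define $Y_{r+1}$ by identifying the two edgelets of every illegal turn simultaneously. This does not identify distinct vertices of that color, and it leaves no illegal turn at them. So the construction can be repeated, and it ends at $T_w$. The resulting \emph{greedy sequence} has the following properties.

\begin{enumerate}
\item[(G1)] Each $Y_r$ is a Grushko splitting. Its natural edges are legal, and every legal path extends to a legal line. Axes of nonperipheral elements that are elliptic in $S$ are legal.
\item[(G2)] The number of orbits of illegal turns is at most $(6N)^2$. Each step removes at least one and at most $6N$ orbits of edgelets.
\item[(G3)] For $r<r'$, each illegal turn $\nu$ of $Y_{r'}$ has an \emph{ancestor}: an illegal turn of $Y_r$, chosen equivariantly, which is crossed by every line that crosses $\nu$.
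\end{enumerate}

Property (G1) passes from $Y_r$ to $Y_{r+1}$. For (G2), illegal turns occur only at natural vertices. Since $T_w$ has trivial edge stabilizers, the two directions of an illegal turn lie in distinct orbits, and those orbits determine the turn up to translation.

For (G3) it suffices to take $r'=r+1$. The far endpoints of the two edgelets of $\nu$ have unique preimages $y_1,y_2\in Y_r$. Every line crossing $\nu$ therefore contains $[y_1,y_2]$. This path has an illegal turn, because $y_1$ and $y_2$ have the same image in $T_w$.

\begin{lemma}\label{LemNotElliptic}
A nonperipheral element $h$ of a proper free factor fixes no point of the completion of $T_\infty$.
\end{lemma}

\begin{proof}
Suppose it does, so that the translation lengths $|h|_{T_t}$ tend to $0$. Let $k$ be the number of edges in a period of its axis in $T_0$. For $w\ge0$, a period of the axis in $T_w$ is a concatenation of at most $k$ paths embedded by $\pi$. By bounded cancellation, $|h|_{T_t}\ge|h|_{T_w}-2k\lambda^{-w}$ for $t\ge w$. Hence $|h|_{T_w}\le2k\lambda^{-w}$.

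Take a greedy sequence ending at $T_w$, for a one-edge splitting in which $h$ is elliptic. The length of $h$ is constant along it, and the axis misses an edge orbit of $Y_0$. Let $Y$ be the last term in which the axis misses an edge orbit. Either $Y=T_w$, or the next term has volume at most $2k\lambda^{-w}$. So the number of edgelet orbits of $Y$, and hence the distance from $Y$ to $T_w$ in $\FS$, is bounded independently of $w$. Since $h$ is elliptic in a collapse of $Y$, the points $\pr T_w$ form a bounded set. This is impossible, as $\phi$ is loxodromic on $\FF$.
\end{proof}

\subsection{Strands and their lifts}\label{SecStrands}

Suppose the Scale Theorem fails, and take a sequence of counterexamples, indexed by $i$, with $N$ fixed. Fix a nonprincipal ultrafilter. \emph{For the rest of Section \ref{SecLower}, every object is a sequence with suppressed index, and every assertion is meant for almost every $i$.} ``Bounded'' means independently of $i$. We allow any bounded constant in the notation $\lesssim$, and we write $x\ll y$ for the negation of $y\lesssim x$. If $x\ll y$ then $x\ll\sqrt{xy}\ll y$.

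By Proposition \ref{PropScale}(1) we may assume that $S$ has one edge orbit. There is $\eps_0\ll\rho(S)$ such that the axis of $b$ passes through no tile of length $\ge\eps_0$. Choose $w$ with $\lambda^{-w}\le\eps_0$, form the greedy sequence $(Y_r)$, and choose $W$ with
$$\eps_0\ll W\ll\rho(S)\asymp\rho(Y_0)\lesssim\vol Y_0.$$
By (G2), every length between $\eps_0$ and $W$ is $\asymp\vol Y_r$ for some $r$.

A \emph{strand} is a tile of length $\asymp W$. Let $K$ be a strand, and let $Y=Y_r$ have volume $v\ll W$. The edge defining $K$ maps to a path $K_w\subset T_w$. Take a path in $Y$ joining preimages of the endpoints of $K_w$. On it choose $x_1,x_2$ over the points of $K_w$ at distance $2v$ from the endpoints. By Lemma \ref{LemRecog}(1), every line through $K$ contains $[x_1,x_2]$.

This path is legal. Otherwise, by (G3), $K$ would determine an edge of $Y_0$, contrary to $W\ll\rho(Y_0)$. So it maps isometrically onto $K$ with its ends trimmed. We call it the \emph{lift} of $K$ to $Y$.

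By Lemma \ref{LemRecog}(1), the lifts of two overlapping strands agree over the overlap, apart from end pieces of length $\lesssim v$. In particular, up to end pieces of that size, lifts are well defined, equivariant, and compatible with the maps $Y_r\to Y_{r'}$.

\begin{lemma}\label{LemLifts}
Let $Y=Y_r$ have volume $v\ll W$, and let $P$ be a subpath of the lift of a strand.
\begin{enumerate}
\item If $|P|\ge\lambda^Cv$, then $P$ contains a filling tuple of translates of each natural edge.
\item If $\eps_0\lesssim\eps\ll v$ and $P$ runs only in natural edges of length $\lesssim\eps$, then $|P|\lesssim\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{LemRecog}(1) gives a tile $J$ of length $\asymp v$ and a natural edge that lies on every path whose image contains $J$. By Lemma \ref{LemReturns} and the Hull Property, after enlarging $J$ by a factor $\lesssim1$ we can take this edge in any prescribed orbit. A second application of Lemma \ref{LemReturns} gives (1).

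For (2), pass to a later term $Y'$ whose volume is $\asymp\eps$ but exceeds the total length of the short edge orbits of $Y$. The translates of the image of $P$ do not cover $Y'$. Apply (1) to $Y'$.
\end{proof}

\subsection{Arms and their periodicity}\label{SecArms}

\begin{definition}
A \emph{window} is a pair $(\eps,L)$ with $\eps_0\lesssim\eps\ll L\ll W$. A \emph{subwindow} $(\eps',L')$ satisfies $\eps\lesssim\eps'\ll L'\lesssim L$. Relative to a window:
\begin{itemize}
\item An \emph{arm} is an oriented leaf segment of length $\gtrsim L$.
\item Two arms are \emph{parallel}, written $X\parallel X'$, if they share an oriented segment of length $\gtrsim L$ that begins within $\lesssim\eps$ of both initial points.
\item A point $o$ cuts a strand into two halves, oriented away from $o$. If the halves are arms parallel to $X$ and $X'$, the strand \emph{links} $X$ to $X'$, and it \emph{carries} each of them.
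\item An arm is \emph{singular} if it is carried by two strands that branch apart in $T_\infty$ within $\lesssim\eps$ of its initial point.
\end{itemize}
\end{definition}

Parallelism is an equivalence relation. All these notions persist in subwindows and are preserved by elements of $E$ of bounded degree. Given a term of the greedy sequence, every window has a subwindow $(\eps',L')$ in which each natural edge is either \emph{thin} (length $\lesssim\eps'$) or \emph{thick} (length $\gtrsim L'$). This is because there are at most $3N$ edge lengths.

\begin{lemma}\label{LemNoRep}
If $g\in\Gamma$ and $X\parallel gX$, then $g=1$.
\end{lemma}

\begin{proof}
Choose $t$ with $\eps\ll\lambda^{-t}\ll L$. The arm $X$ lies in a tile of level less than $t$, so it lifts isometrically to $T_t$. By Lemma \ref{LemRecog}(1), this lift and its $g$-translate share a path of length $\gtrsim L$. The element $g$ shifts the middle of that path along itself by $\lesssim\eps$, which is less than half an edge. So $g$ stabilizes an edge.
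\end{proof}

Now choose $r<r'$ such that $v=\vol Y_r$ and $v'=\vol Y_{r'}$ satisfy
\begin{equation}\label{EqTimes}
\eps\ll v'\ll v\ll L.
\end{equation}
For an illegal turn $\nu$ of $Y_{r'}$, let $X(\nu)\subset T_\infty$ be the segment from the image of the vertex of $\nu$ to the image of the vertex of its ancestor in $Y_r$. Then $X(g\nu)=gX(\nu)$.

\begin{lemma}\label{LemTrace}
Suppose two strands carry $X$, and their lifts to $Y_{r'}$ branch apart at an illegal turn $\nu$ whose image is within $\lesssim v'$ of the initial point of $X$. Then $X(\nu)\parallel X$ in the window $(v',v)$.
\end{lemma}

\begin{proof}
Since $v\ll L$, the lifts to $Y_r$ also agree along most of $X$. Followed toward the initial point of $X$, they branch apart at a vertex $y$. Extend the two branches to legal rays from $y$. Their union is a line that crosses $\nu$ in $Y_{r'}$, and its only possible illegal turn in $Y_r$ is at $y$. So that turn is the ancestor of $\nu$.

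Legal lines stay legal. The branching turn is therefore illegal at each step from $r$ to $r'$, and at each step the branch point advances by at least one edgelet. So $X(\nu)$ runs along both strands in the direction of $X$, and by (G2) it has length $\gtrsim(r'-r)\lambda^{-w}\gtrsim v$.
\end{proof}

\begin{lemma}\label{LemFew}
There is $m=m(N)$ with the following property. Any bounded list of singular arms represents at most $m$ orbits of parallelism classes, after passing to a subwindow.
\end{lemma}

\begin{proof}
For each arm choose two strands witnessing that it is singular. In terms of the greedy sequence with volume $\ll L$, their lifts branch apart at a turn which is illegal up to some time and legal afterwards. The list is bounded, so we can arrange \eqref{EqTimes} so that each of these turns is either illegal at time $r'$ or legal at time $r$. Pass to a subwindow $(\eps',L')$ of $(v',v)$ in which each natural edge of $Y_r$ is thin or thick.

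In the illegal case, the arm is parallel to some $X(\nu)$ by Lemma \ref{LemTrace}. In the legal case, the branch vertex in $Y_r$ maps to the branch vertex of the lifts to $T_w$. Its image in $T_\infty$ is thus within $\lesssim\eps$ of the initial point of the arm. By Lemma \ref{LemLifts}(2), the common part of the two lifts enters a thick edge within distance $\lesssim\eps'$ of this vertex, and it then crosses that edge. So the arm is parallel to the image of an oriented natural edge. We may take $m=(6N)^2+6N$.
\end{proof}

\begin{lemma}\label{LemLinked}
Suppose a strand $K$ links $X$ to $X'$. Let $\theta,\theta'\in E$ have the same bounded positive degree, with $\theta X\parallel X$ and $\theta'X'\parallel X'$. Then $\theta$ and $\theta'$ have the same fixed point in the completion of $T_\infty$.
\end{lemma}

\begin{proof}
Let $o\in K$ be the point in the definition of linking, choose $r,r'$ as in \eqref{EqTimes}, and put $Y=Y_{r'}$. Let $M$ be a bounded integer, specified below. For $0\le j\le M$ the strands $\theta^jK$ all carry $X$, and the points $\theta^jo$ are within $\lesssim\eps$ of $o$. Their lifts to $T_w$ share a segment along $X$, beginning at a point $z$ whose image is within $\lesssim\eps$ of $o$. Let $x_j\in Y$ be the point over $z$ on the lift of $\theta^jK$.

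\emph{Step 1: the $x_j$ take at most $m'=(6N)^2+1$ values.} The lifts to $Y$ agree along $X$ except within $\lesssim v'$ of its initial point. Followed back from a common point to the $x_j$, they form a rooted tree. Each turn $\nu$ between two outgoing branches is illegal, since those branches have the same image in $T_w$. By Lemma \ref{LemTrace}, $X(\nu)\parallel X$ in the window $(v',v)$. By Lemma \ref{LemNoRep}, no two of these turns lie in the same orbit. The bound now follows from (G2).

\emph{Step 2: short elements.} Define $x'_j$ in the same way from the strands $\theta'^jK$ and the arm $X'$. By van der Waerden's theorem, if $M=M(N)$ is large there is a progression $j_0,j_0+d,\dots,j_0+(N+1)d$ on which $(x_j,x_j')$ has a constant value $(x,x')$.

The element $\delta_j=\theta^j\theta'^{-j}$ lies in $\Gamma$. It takes $\theta'^jK$ to $\theta^jK$ and $\theta'^jo$ to $\theta^jo$. So for $j$ in the progression, $x$ and $\delta_jx'$ both lie on the lift of $\theta^jK$, at distance $\lesssim\eps$ from each other. Put $c=\theta^d\theta'^{-d}$. The elements
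$$c_k=\delta_{j+d}\,\delta_j^{-1}=\theta^jc\,\theta^{-j},\qquad j=j_0+kd,\quad0\le k\le N,$$
therefore move $x$ by $\lesssim\eps\ll\vol Y$. The paths $[x,c_kx]$ all miss some orbit of edgelets, so $\langle c_0,\dots,c_N\rangle$ does not fill.

\emph{Step 3: conclusion.} Apply Lemma \ref{LemChain} to $\langle c_0,c_1\rangle$ and $\theta^d$. It shows that $\langle c_0,c_1\rangle$ is peripheral, and hence so is $\langle c,\theta^dc\,\theta^{-d}\rangle$.

If $c=1$ then $\theta^d=\theta'^d$. Otherwise $c$ fixes a unique vertex of each $T_t$, and these vertices have a common image $y\in T_\infty$. The element $\theta^dc\,\theta^{-d}$ fixes the same vertices, so $\theta^dy=y$. Then also $\theta'^dy=c^{-1}\theta^dy=y$. In both cases $\theta$ and $\theta'$ have the same fixed point.
\end{proof}

\subsection{Finishing the proof: a closed chain of arms}\label{SecChain}

\begin{lemma}\label{LemClosed}
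There exist a window, a nonperipheral element $h$ of a proper free factor, a bounded $k\ge1$, and singular arms $X_j$ $(j\in\Z)$, such that $X_{j+k}=hX_j$ and each $X_{j-1}$ is linked to $X_j$.
\end{lemma}

\begin{proof}
Choose $Y=Y_r$ with $\eps_0\ll\vol Y\ll W$. Choose a window $(\eps,L)$ with $L\lesssim\vol Y$ in which every natural edge is thin or thick. Some edge is thick.

By Lemma \ref{LemLifts}(1), each natural edge maps isometrically to a leaf segment. The axis of $b$ is legal. If it crosses a natural edge, then by Lemma \ref{LemRecog}(2), applied in $T_w$, it passes through the image of that edge trimmed by $\lambda^{-w}$. So it crosses only edges of length $\lesssim\eps_0$. Let $U$ be the component of the union of thin edges that contains this axis. Its stabilizer $B$ is a proper free factor.

Fix the lift $P$ of one strand, and define a graph $\W$ as follows. The vertices are the oriented thick edges starting in $U$. Two are joined if some translate of $P$ enters $U$ along the reverse of one and leaves along the other. Each vertex gives an arm, and by Lemma \ref{LemLifts}(2) adjacent vertices give linked arms. The group $B$ acts on $\W$ with at most $6N$ orbits of vertices.

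We claim that some component of $\W$ has nonperipheral stabilizer. Suppose not. Detach the thick edges from the translates of $U$ and reattach them equivariantly, putting all edges of each component of $\W$ at one point of $U$ fixed by the stabilizer of that component. In the resulting tree, the convex hull of the thick edges of $P$ contains no edge of $\Gamma U$. Collapse everything except the orbit of one edge on the axis of $b$. By Lemma \ref{LemLifts}(1), a filling subgroup then fixes a vertex. But the action has trivial edge stabilizers and $b$ is not elliptic, so this is impossible.

The stabilizer of such a component is generated by elements that move a base vertex a bounded distance in $\W$. Two nontrivial peripheral elements with distinct fixed points have nonperipheral product. So some generator, or product of two generators, is a nonperipheral element $h\in B$. A bounded path from the base vertex to its $h$-translate gives a chain as in the statement, except that the arms may not be singular.

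Among all such chains for $h$, in all windows, take one with $k$ least. The strand linking $X_{j-1}$ to $X_j$ and the strand linking $X_j$ to $X_{j+1}$ both carry $X_j$. If $X_j$ is not singular, they stay together for a distance $\gg\eps$ beyond its initial point. Then $X_{j-1}\parallel X_{j+1}$ in a subwindow. For $k\le2$ this contradicts Lemma \ref{LemNoRep}, since $X_{j+1}$ is $hX_{j-1}$ or $h^2X_{j-1}$. For $k\ge3$ we can delete $X_j$, $X_{j+1}$ and their $\langle h\rangle$-translates, contradicting minimality.
\end{proof}

\begin{proof}[Proof of the Scale Theorem]
Apply Lemma \ref{LemFew} to the singular arms $\Phi^sX_j$, for $0\le s\le m$ and $0\le j<k$. In the resulting subwindow, for each $j$ two of these arms are parallel up to translation. So there is $\theta_j\in E$, of degree between $1$ and $m$, with $\theta_jX_j\parallel X_j$. Passing to powers, we may assume all the degrees equal $m!$.

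Put $\theta_k=h\theta_0h^{-1}$, so that $\theta_kX_k\parallel X_k$. By Lemma \ref{LemLinked}, the elements $\theta_0,\dots,\theta_k$ all have the same fixed point. Hence $h$ fixes that point, contradicting Lemma \ref{LemNotElliptic}.
\end{proof}

\section{Acylindricity: proof of Theorem B}\label{SecAcyl}

Now let $\Gamma=F_n$ and $\A=\emptyset$, with $n\ge3$. Let $\delta$ be a hyperbolicity constant for $\FS$ and $\FF$. Besides Section \ref{SecLower}, we use the following results.
\begin{itemize}
\item The projection of a geodesic of $\FS$ is uniformly Hausdorff close to a geodesic of $\FF$ \cite[Theorem 1.1]{KR}. Projections of fold paths are uniform reparameterized quasigeodesics \cite{HM1}.
\item Elements with a filling attracting lamination have stable translation length on $\FS$ bounded below by a positive constant depending only on $n$ \cite[Theorem A]{HM3}.
\item The kernel $\IA$ of the action on $H_1(F_n;\Z/3)$ is torsion-free and has finite index. Its elements fix each periodic conjugacy class of free factors \cite[Theorem II.3.1]{HM5}. Each of its polynomially growing elements fixes a one-edge free splitting, and the remaining elements have attracting laminations \cite{BFH2}.
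\end{itemize}

Suppose Theorem B fails. Then there are $D$ and geodesics $[x_i,y_i]$ in $\FF$, of length tending to infinity, such that the number of elements moving both endpoints by at most $D$ tends to infinity. After doubling $D$, the same is true of elements of $\IA$.

As before, we fix an ultrafilter and suppress $i$. Let $\G$ be the group of sequences in $\IA$ that move both endpoints a bounded distance, modulo almost everywhere equality. Let $\Sigma\subset\G$ consist of those that move the endpoints by at most $D$. Then $\Sigma$ is infinite, and we derive a contradiction. Integers such as $k,t,u$ below do not depend on $i$.

\subsection{Ruling out reducible elements}

\begin{lemma}\label{LemIrred}
Every nontrivial $h\in\G$ is fully irreducible.
\end{lemma}

\begin{proof}
Suppose not. Then $h$ fixes the conjugacy class of a proper free factor $B_0$.

\emph{Step 1. Given a bounded list of free factors, there is $Q\in\FS$ whose projection is at unbounded distance from each of them, with $d(Q,h^kQ)\le4\delta$ for every $k$.}

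One endpoint of the geodesic, say $y$, is at unbounded distance from $B_0$. Let $Z$ be the $h$-invariant set of splittings in which $B_0$ is elliptic. Choose $S_1$ projecting near $y$, and let $S_0\in Z$ be nearest to $S_1$. The projection of $[S_0,S_1]$ is coarsely connected and has unbounded diameter. So we can choose $Q\in[S_0,S_1]$ with projection at unbounded distance from $B_0$, from $y$, and from the listed factors.

The geodesics $[S_0,h^kS_0]$ and $[S_1,h^kS_1]$ project boundedly close to $B_0$ and to $y$ respectively. Hence $Q$ is within $2\delta$ of a point $Q'\in h^k[S_0,S_1]$. Distance to $Z$ parameterizes that geodesic by arc length, and $d(h^kQ,Z)=d(Q,Z)$. So $d(Q',h^kQ)\le2\delta$.

\emph{Step 2. If $h$ fixes the conjugacy class of a proper free factor $B$, then it has finite order in $\Out(B)$.}

We may assume that $B$ has rank at least $2$. Put $B$ in the list of Step 1. Then $B$ acts freely on every splitting $S$ at bounded distance from $Q$. Its minimal subtree $S_B$ is a vertex of the spine of the outer space of $B$, and adjacent splittings give equal or adjacent vertices. So every $h^k$ moves $Q_B$ by at most $4\delta$ in the spine. The action of $\Out(B)$ on the spine is proper and cocompact, so only boundedly many elements do this.

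\emph{Step 3.} By Step 1 and the lower bound on $\FS$, $h$ has no filling attracting lamination. The free factor support of a nonfilling attracting lamination would be an invariant proper free factor on which $h$ has infinite order, contrary to Step 2. So $h$ grows polynomially and fixes a one-edge splitting.

Replace $h$ by a bounded power that preserves the orientation of the edges and is trivial in the outer automorphism groups of the vertex groups. Let $\Psi\in\Aut(F_n)$ be the representative that fixes a chosen edge, and let $B,B'$ be the stabilizers of its endpoints. Then $\Psi$ restricts to inner automorphisms of $B$ and $B'$.

These restrictions are not both trivial. For a separating edge this holds because $h\ne1$. For a nonseparating edge, write $F_n=B*\langle c_0\rangle$ and $B'=c_0Bc_0^{-1}$. If both were trivial, then $\Psi(c_0)=c_0b$ with $b$ central in $B$, so $b=1$ because $n\ge3$.

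Say that $\Psi|B$ is nontrivial, hence of infinite order. Being inner on $B'$, $\Psi$ fixes some nontrivial $c\in B'$. Put $B$ and $B'$ in the list of Step 1. For $S$ at bounded distance from $Q$, the element $c$ has an axis in $S$. No ray of this axis lies in $S_B$, since no power of $c$ lies in $B$. Mark $S_B$ at the point nearest to the attracting end of $c$.

This marked point is preserved by collapse maps. So we obtain a $1$-Lipschitz map from a ball about $Q$ to the spine of pointed free $B$-trees, on which $\Aut(B)$ acts properly and cocompactly. Since $\Psi$ fixes $c$, the image of $h^kQ$ is $(\Psi|B)^k$ applied to the image of $Q$. As in Step 2, $\Psi|B$ has finite order, a contradiction.
\end{proof}

\subsection{Translation along the geodesic}

From here on, the constants in $O(1)$, $\lesssim$ and $\asymp$ depend only on $n$ and $D$.

Parameterize $[x,y]$ by arc length as $z(\xi)$, with midpoint $z=z(0)$. By thinness of quadrilaterals, for each $g\in\G$ there is a real number $a(g)$ such that $gz(\xi)$ is within $O(1)$ of $z(\xi+a(g))$ for every fixed $\xi$. Thus $a$ is a quasimorphism of defect $O(1)$, and we replace it by its homogenization. We have $a(g)=O(1)$ for $g\in\Sigma$. By Lemma \ref{LemIrred} and Theorem A, $|a(g)|\ge A$ for all $g\ne1$.

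Fix a nontrivial $\phi\in\Sigma$, use the notation of Section \ref{SecScale} for it, and put $s(g)=a(g)/a(\phi)$. The orbit $(\phi^tz)$ is a quasigeodesic with constants $O(1)$. The points $\pr T_t$ lie on a uniform reparameterized quasigeodesic at finite Hausdorff distance from it, hence at distance $O(1)$. After shifting the indices, $\pr T_0$ is within $O(1)$ of $z$.

It follows that $\pr(gT_t)$ is within $O(1)$ of $\pr T_{t'}$, where $t'$ is an integer nearest to $t-s(g)$. Corollary \ref{CorLip} and Proposition \ref{PropScale} give
\begin{equation}\label{EqRho}
\rho(gT_t)\asymp\lambda^{s(g)-t}\qquad(g\in\G,\ t\in\Z).
\end{equation}

\subsection{Loops made of tiles}

A turn of $T$ is \emph{taken} if it is crossed by some $f^k(e)$. There are boundedly many orbits of turns. The set of orbits crossed by the first $k$ iterates stops growing as soon as it fails to grow once. So, after increasing $\kappa$, each $f^\kappa(e)$ crosses a translate of every taken turn.

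Let $\cL_t$ be the set of nontrivial conjugacy classes whose axes in $T_t$ cross only taken turns. Then $\cL_t\subset\cL_{t+1}$, and $\pi$ embeds these axes. For $\beta\in\cL_t$, write $|\beta|=|\beta|_{T_t}=|\beta|_{T_\infty}$. Let $\#^t_\nu(\beta)$ be the number of times $\beta$ crosses the orbit of the taken turn $\nu$ of $T_t$. By the choice of $\kappa$,
\begin{equation}\label{EqWeights}
\#^t_\nu(\beta)\asymp\lambda^t|\beta|\qquad\text{for all }\beta\in\cL_{t-\kappa}\text{ and all taken }\nu.
\end{equation}

\begin{lemma}\label{LemLinear}
Let $S$ be a metric Grushko splitting, and suppose $\lambda^{-t}\ge\lambda^C\rho(S)$.
\begin{enumerate}
\item There are numbers $a_\nu\ge0$ such that $|\beta|_S=\sum_\nu a_\nu\,\#^t_\nu(\beta)$ for all $\beta\in\cL_t$.
\item If the natural edges of $S$ have length $\gtrsim1$, then $|\beta|_S\gtrsim\lambda^t|\beta|$ for $\beta\in\cL_t$.
\item Each turn of $S$ crossed by the axis of some $\beta\in\cL_t$ is determined by a tile of level $t-\kappa$.
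\end{enumerate}
\end{lemma}

\begin{proof}
For each edge $e$ of $T_t$, the interior of $\pi(e)$ contains a tile that determines a natural edge $\sigma(e)$ of $S$. Make these choices equivariantly. Let $(e_j)$ be the consecutive edges on the axis of $\beta$ in $T_t$. We claim that the edges $\sigma(e_j)$ occur in weakly increasing order along the axis in $S$.

Let $\gamma_j$ be the image of $e_j$ in $T_w$, for $w$ very large. Let $U_j$ and $V_j$ be the sets of ends behind and ahead of $\gamma_j$. By Lemma \ref{LemRecog}(2), every line from $U_j$ to $V_j$ crosses $\sigma(e_j)$. So $\sigma(e_j)$ separates $U_j$ from $V_j$. Every end lies in $V_j\cup U_{j+1}$. Hence the rear side of $\sigma(e_j)$ is contained in $U_{j+1}$, and so in the rear side of $\sigma(e_{j+1})$. This proves the claim.

For $\nu=(e,e')$, let $a_\nu$ be the distance between the midpoints of $\sigma(e)$ and $\sigma(e')$. The claim gives (1). A period of $\beta$ contains $\gtrsim\lambda^t|\beta|$ edges from a single orbit, and $\sigma$ is injective on each orbit, which gives (2). For (3), the given turn lies between $\sigma(e_j)$ and $\sigma(e_{j+1})$ for some $j$, and $\pi(e_j\cup e_{j+1})$ lies in a tile of level $t-\kappa$.
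\end{proof}

Each $\cL_t$ is nonempty, since long tiles cross some oriented edge orbit twice. For the $i$th term of our sequence choose $\alpha\in\cL_{-i}$. Then $\alpha\in\cL_t$ for every fixed $t$.

\begin{lemma}\label{LemCarried}
For all $g\in\G$ and $t\in\Z$ we have $g\alpha\in\cL_t$.
\end{lemma}

\begin{proof}
Transport the notion of a taken turn from $T_u$ to $g^{-1}T_u$. Suppose $\alpha$ crosses a turn $\nu$ of $g^{-1}T_t$ that is not taken. By Lemma \ref{LemLinear}(3) and \eqref{EqRho}, $\nu$ is determined by a tile $J$ of length $\lesssim\lambda^{-s(g)-t}$.

Form the directed graph whose vertices are the oriented edges of $T/F_n$ and whose arcs are the taken turns. It is not a single cycle, since otherwise the homotopy equivalence $f$ would wrap the corresponding loop $\lambda>1$ times around itself. A shortest directed cycle therefore omits a vertex. It gives a loop that crosses only taken turns and crosses some edge $e$ at most once.

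For $u<t$, let $b$ be this loop in $g^{-1}T_u$. If it misses $e$, it is elliptic in the one-edge splitting dual to $e$. Otherwise $F_n=B*\langle b\rangle$, where $B$ is carried by the complement of $e$, and this splitting has a common refinement with the one dual to $e$. In both cases $b$ is elliptic in a splitting at distance $O(1)$ from $g^{-1}T_u$ in $\FS$.

By the Scale Theorem and \eqref{EqRho}, the axis of $b$ passes through a tile of length $\gtrsim\lambda^{-s(g)-u}$. If $t-u$ is large, this tile contains a translate of $J$, so $b$ crosses a translate of $\nu$. But $b$ crosses only taken turns in $g^{-1}T_u$, and hence also in $g^{-1}T_t$.
\end{proof}

Put $F(g)=|g\alpha|/|\alpha|$. Give $gT_0$ the metric transported from $T_0$, so that $|\beta|_{gT_0}=|g^{-1}\beta|_{T_0}$.

\begin{lemma}\label{LemGrowth}
$F(g)\asymp\lambda^{s(g)}$ for all $g\in\G$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{LemLinear}(2) to $S=g^{-1}T_0$, with $\lambda^{-t}\asymp\rho(S)\asymp\lambda^{-s(g)}$. This gives $F(g)\gtrsim\lambda^{s(g)}$.

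Next apply Lemma \ref{LemLinear}(1) to $S=gT_0$, with $t$ sufficiently negative. By Lemma \ref{LemCarried} and \eqref{EqWeights},
$$|\alpha|=\sum_\nu a_\nu\#^t_\nu(g\alpha)\asymp F(g)\sum_\nu a_\nu\#^t_\nu(\alpha)=F(g)\,|g^{-1}\alpha|.$$
So $F(g)F(g^{-1})\asymp1$, and the lower bound for $g^{-1}$ gives the upper bound for $g$.
\end{proof}

\subsection{Finishing the proof: counting weight vectors}

Put $\eta=A/(2|a(\phi)|)$, so that $|s(\psi)|\ge2\eta$ for every nontrivial $\psi\in\G$. By Lemma \ref{LemGrowth} and homogeneity of $s$, there is an integer $k$ such that
\begin{equation}\label{EqBig}
|\log_\lambda F(\psi^k)|>k\eta\qquad\text{for all nontrivial }\psi\in\G.
\end{equation}
For $g\in\Sigma$ and $t\in\Z$ consider the vector
$$v_t(g)=\Bigl(\log_\lambda\frac{\#^t_\nu(g\alpha)}{\#^t_\nu(\alpha)}\Bigr)_\nu.$$
By \eqref{EqWeights} and Lemmas \ref{LemCarried} and \ref{LemGrowth}, each coordinate is $s(g)+O(1)=O(1)$. So all these vectors lie in one cube, whose side and dimension do not depend on $g$ or $t$. Choose $M$ so that among any $M$ points of this cube, two differ by at most $\eta$ in every coordinate.

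Take $M$ distinct elements of $\Sigma$. Choose $t$ so negative that Lemma \ref{LemLinear} applies to all the finitely many trees $g(g^{-1}g')^{-j}T_0$, where $g,g'$ are among these elements and $0\le j<k$. For some $g\ne g'$, the vectors $v_t(g)$ and $v_t(g')$ differ by at most $\eta$ in every coordinate.

Put $\psi=g^{-1}g'$, and let $S=g\psi^{-j}T_0$. Then
$$|g\alpha|_S=|\psi^j\alpha|\qquad\text{and}\qquad|g'\alpha|_S=|\psi^{j+1}\alpha|.$$
By Lemma \ref{LemLinear}(1), these are values of the same linear form with nonnegative coefficients, on two vectors whose coordinate ratios lie in $[\lambda^{-\eta},\lambda^\eta]$. Hence
$$\lambda^{-\eta}\le F(\psi^{j+1})/F(\psi^j)\le\lambda^\eta\qquad(0\le j<k).$$
Multiplying these inequalities gives $|\log_\lambda F(\psi^k)|\le k\eta$, which contradicts \eqref{EqBig}. This proves Theorem B. \qed

\begin{thebibliography}{CFKM}
\small
\bibitem[BF1]{BF} M. Bestvina and M. Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. 256 (2014).
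\bibitem[BF2]{BF2} M. Bestvina and M. Feighn, \emph{Subfactor projections}, J. Topol. 7 (2014).
\bibitem[BFH1]{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. 7 (1997).
\bibitem[BFH2]{BFH2} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $\Out(F_n)$, I and II}, Ann. of Math. 151 (2000) and 161 (2005).
\bibitem[Bo]{Bow} B. Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. 171 (2008).
\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[CFKM]{CFKM} M. Carette, S. Francaviglia, I. Kapovich and A. Martino, \emph{Corrigendum: ``Spectral rigidity of automorphic orbits in free groups''}, Algebr. Geom. Topol. 14 (2014), 3081--3088.
\bibitem[DDMP]{DDMP} S. Donoso, F. Durand, A. Maass and S. Petite, \emph{On automorphism groups of low complexity subshifts}, arXiv:1501.00510.
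\bibitem[EM]{EM} B. Espinoza and A. Maass, \emph{On the automorphism group of minimal $S$-adic subshifts of finite alphabet rank}, arXiv:2008.05996.
\bibitem[FM]{FM} S. Francaviglia and A. Martino, \emph{Stretching factors, metrics and train tracks for free products}, Illinois J. Math. 59 (2015).
\bibitem[GH]{GH} V. Guirardel and C. Horbez, \emph{Boundaries of relative factor graphs and subgroup classification for automorphisms of free products}, arXiv:1901.05046.
\bibitem[HM1]{HM1} M. Handel and L. Mosher, \emph{Relative free splitting and free factor complexes I}, arXiv:1407.3508.
\bibitem[HM2]{HM2} M. Handel and L. Mosher, \emph{Relative free splitting complexes II: Stable translation lengths and the Two Over All Theorem}, arXiv:2212.09907.
\bibitem[HM3]{HM3} M. Handel and L. Mosher, \emph{Relative free splitting and free factor complexes III: Stable translation lengths and filling paths}, arXiv:2503.07532.
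\bibitem[HM4]{HM4} M. Handel and L. Mosher, \emph{Relative free splitting and free factor complexes: An overview}, arXiv:2607.19249.
\bibitem[HM5]{HM5} M. Handel and L. Mosher, \emph{Subgroup decomposition in $\Out(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).
\bibitem[KR]{KR} I. Kapovich and K. Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, arXiv:1206.3626.
\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).
\bibitem[W]{Webb} R. Webb, \emph{Combinatorics of tight geodesics and stable lengths}, Trans. Amer. Math. Soc. 367 (2015).
\end{thebibliography}

\end{document}
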